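\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,cite}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\ve}{\varepsilon}

\title{Convergence of the virial expansion\\ for the unitary Fermi gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
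We study spin-$\frac12$ fermions in three dimensions with two-body point interactions of arbitrary scattering length, including the unitary limit. We prove that the expansions of the pressure in the fugacity and in the density have a positive radius of convergence in the thermodynamic limit, and that correlations decay exponentially at small fugacity. In particular, the unitary Fermi gas has no off-diagonal long-range order above a universal multiple of the Fermi temperature. The proof combines a decoupling into small boxes and a rough entropy bound with the finite speed of wave propagation in configuration space.
\end{abstract}

\smallskip
\noindent \textbf{Mathematics Subject Classification (2020).} 82B10, 82B21, 81Q10

\noindent \textbf{Keywords.} point interactions, unitary Fermi gas, virial expansion, cluster expansion

\section{Introduction}

Cold fermionic atoms near a Feshbach resonance are well described by a two-component gas with zero-range interactions \cite{zwerger}. The only interaction parameter is the scattering length $a$, and in the unitary limit $1/a=0$ there is no small coupling constant. Much of what is known quantitatively about this gas at high temperature comes from the virial expansion, that is, the Taylor series of the pressure in the fugacity or in the density \cite{HM,Liu}. Its second coefficient goes back to Beth and Uhlenbeck \cite{BU}, the next ones have been computed numerically \cite{LHD,YB,HD}, and the series is a benchmark for measurements of the equation of state \cite{Nas,Ku}. To our knowledge it has remained open whether the series converges for any non-zero fugacity. This is not a formality: the standard diagrammatic series for the same gas have been argued to have zero radius of convergence \cite{ROVW}. In this paper we prove that the virial expansion converges.

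For two particles, a point interaction with $\alpha=1/a$ can be described in the relative coordinate by a weighted Dirichlet form. With
\begin{equation}\label{defg}
g(r)=\frac{e^{-\alpha|r|}}{|r|}=\frac1{|r|}-\frac1a+O(|r|),
\end{equation}
the energy of the wave function $gf$ is proportional to
\begin{equation}\label{two}
\int_{\R^3} g(r)^2\left(|\nabla f(r)|^2-\alpha^2|f(r)|^2\right)\dd r .
\end{equation}
The many-body model with this behavior at each two-body collision was formulated in \cite{DFT,FT}. Its stability depends on the Pauli principle. Stability was shown for $N+1$ particles in \cite{CDFMT,MS1} and for $2+2$ particles in \cite{MS2}, in suitable ranges of the mass ratio. For equal masses, a lower bound linear in the particle number and the existence of the thermodynamic limit were obtained very recently in \cite{NM}.

The known convergence theorems for quantum gases do not apply to this model. Ginibre's theorem \cite{Gin} and its refinements (see, e.g., \cite{PU}) use the Feynman--Kac formula and require a classically stable potential. They discard the fermionic signs, and without these signs the zero-range gas collapses already for three particles. The result closest to ours is due to Brydges and Federbush \cite{BF}, who adapted the expansion of Glimm, Jaffe and Spencer \cite{GJS} to potentials that are stable only quantum mechanically. They need the Hamiltonian to remain stable when the interaction is multiplied by $4$. A point interaction leaves no such room. If a family of potentials approximating it is multiplied by any fixed factor larger than one, the two-body binding energy diverges in the zero-range limit.

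Our use of a weighted Dirichlet form follows the work \cite{MS} of Moser and Seiringer on a different many-body version of \eqref{two}, in which the other particles screen the interaction. They showed that this model is trivial in the thermodynamic limit. Their proof and ours share some features. Since a weighted Dirichlet form is local, the container can be cut into small boxes by boundary conditions, and a rough count of states then turns a comparison of operators into a comparison of partition functions. The interaction is never separated from the kinetic energy.

Boundary conditions by themselves only give inequalities, with errors proportional to the area of the walls. To obtain analyticity, we remove the walls again by inclusion--exclusion, in the spirit of \cite{GJS,BF}. The new ingredient is an exact cancellation in the resulting alternating sums, which appears when the heat semigroup is expressed through the wave equation in configuration space. It replaces the path integral estimates of \cite{Gin,BF}.

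The model and the results are stated in Section~\ref{sec:model}, and the proofs occupy Sections~\ref{sec:outline}--\ref{sec:trap}.

\section{Model and main results}\label{sec:model}

Consider $N$ fermions of one species at $x_1,\dots,x_N$ and $M$ of another at $y_1,\dots,y_M$, all of mass $\frac12$. We write $n=N+M$ and $\vec x=(x_1,\dots,y_M)\in\R^{3n}$. For an open set $\Omega\subset\R^3$ the Hilbert space is
\[
\HH_{N,M}(\Omega)=\textstyle\bigwedge^N L^2(\Omega)\otimes\bigwedge^M L^2(\Omega).
\]
Fix $\alpha\in\R$ and let $g_{ij}=g(x_i-y_j)$. We call the sets $\pi_{ij}=\{x_i=y_j\}$ collision planes, and denote by $\Sigma$ the set of points lying on at least two of them. Let $\CC(\Omega)$ consist of all $\psi\in\HH_{N,M}(\Omega)$ of the form
\begin{equation}\label{core}
\psi=f\prod_{i,j}g_{ij},\qquad f\in C_c^\infty(\Omega^n\setminus\Sigma).
\end{equation}
After averaging over the direction of $x_i-y_j$, these functions satisfy the Bethe--Peierls condition with scattering length $1/\alpha$. The energy form is
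\begin{equation}\label{form}
\E(\phi,\psi)=\lim_{\ve\to0}\int_{\min_{i,j}|x_i-y_j|>\ve}\overline{\phi}\,(-\Delta\psi)\,\dd\vec x,
\qquad \E(\psi)=\E(\psi,\psi).
\end{equation}
We check in Section~\ref{sec:energy} that it reduces to \eqref{two} near each plane, and that it is closable and bounded below by $-\kappa^2n$, where
\[
\kappa=\max\{\alpha,0\}.
\]
For $\alpha>0$, the two-body binding energy is $2\kappa^2$. The Hamiltonian $H_\Omega$ is the operator associated with the closure of $\E$ on $\CC(\Omega)$. It has Dirichlet boundary conditions on $\partial\Omega$.

For $\Omega=\R^3$ this is the usual model. In \cite{DFT,FT} the form is written in terms of a regular part in $H^1$ and a charge in $H^{1/2}$, and it is continuous in these norms. The functions \eqref{core} are dense in that domain, because subspaces of codimension three are negligible for both norms. We shall not need this representation.

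For a bounded open set $\Lambda$, an inverse temperature $\beta>0$ and fugacities $z=(z_1,z_2)\in\mathbb{C}^2$, the partition function is
\begin{equation}
Z_\Lambda(z)=\sum_{N,M\ge0}z_1^Nz_2^M\,\tr_{\HH_{N,M}(\Lambda)}e^{-\beta H_\Lambda}.
\end{equation}
It is an entire function by Proposition~\ref{prop:entropy} below. Let $\lambda=(4\pi\beta)^{1/2}$ be the thermal wavelength, and let $\Lambda_L=(-L/2,L/2)^3$. Logarithms of partition functions are always chosen to vanish at $z=0$.

\begin{theorem}\label{thm:main}
There are universal constants $0<c_0\le1$ and $c<\infty$ with the following property. For $\beta>0$ and $\alpha\in\R$, let
\begin{equation}\label{radius}
z_*=c_0\,(1+\beta\kappa^2)^{-3/2}e^{-\beta\kappa^2},\qquad \DD=\{z\in\mathbb{C}^2:|z_1|,|z_2|<z_*\}.
\end{equation}
Then $Z_\Lambda$ has no zeros in $\DD$, for any bounded open $\Lambda$. Moreover, there is an analytic function
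\begin{equation}\label{series}
P(z)=\sum_{N+M\ge1}b_{N,M}\,z_1^Nz_2^M
\end{equation}
on $\DD$, with $|P|\le c$ and $|b_{N,M}|\le c\,z_*^{-N-M}$, such that
\begin{equation}\label{limit}
\left|\frac{\lambda^3}{L^3}\ln Z_{\Lambda_L}(z)-P(z)\right|\le c\,\frac\lambda L\qquad\text{for $z\in\DD$ and $L\ge\lambda$.}
\end{equation}
\end{theorem}

The pressure is $P/(\beta\lambda^3)$, and the densities are $\rho_\sigma=\lambda^{-3}z_\sigma\,\partial P/\partial z_\sigma$ for $\sigma=1,2$. By \eqref{limit}, the $b_{N,M}$ are the limits of the finite-volume cluster coefficients. In particular, $b_{1,0}=b_{0,1}=1$. At unitarity and for negative scattering length, the radius $z_*=c_0$ is universal.

\begin{corollary}\label{cor:virial}
There is a universal $c_0'>0$ such that the fugacities and the pressure are given by convergent power series in $(\rho_1,\rho_2)$ for $\lambda^3|\rho_1|,\lambda^3|\rho_2|<c_0'z_*^2$. Positive densities in this range correspond to $0<z_1,z_2<z_*$.
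\end{corollary}

To describe correlations, we identify $\bigoplus_{N,M}\HH_{N,M}(\Lambda)$ with the fermionic Fock space over $L^2(\Lambda)\otimes\mathbb{C}^2$. For $B\subset\R^3$, let $\mathfrak A(B)$ be the $C^*$-algebra generated by the annihilation operators $a_\sigma(h)$ with $h\in L^2(B)$. We write $\langle\,\cdot\,\rangle_L$ for the grand canonical Gibbs state in $\Lambda_L$.

\begin{theorem}\label{thm:corr}
Let $0<z_1,z_2<z_*$. Then $\langle O\rangle=\lim_{L\to\infty}\langle O\rangle_L$ exists for every ball $B$ and every $O\in\mathfrak A(B)$. If $B_1,B_2$ are balls of radius $R$ and $O_i\in\mathfrak A(B_i)$, then
\begin{equation}\label{decay}
\left|\langle O_1O_2\rangle-\langle O_1\rangle\langle O_2\rangle\right|\le C\,\|O_1\|\,\|O_2\|\,e^{-\dist(B_1,B_2)/\lambda},
\end{equation}
where $C$ depends only on $R/\lambda$.
\end{theorem}

The observables need not conserve the particle number. If $O_1$ creates a pair of fermions and $O_2$ annihilates one, \eqref{decay} excludes off-diagonal long-range order. For $\alpha\le0$, Corollary~\ref{cor:virial} shows that this applies whenever the temperature exceeds a universal multiple of $(\rho_1+\rho_2)^{2/3}$. In this sense the critical temperature for pair condensation is at most a constant times the Fermi temperature.

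The coefficients $b_{N,M}$ are often computed in a harmonic trap and then converted by a local density approximation \cite{LHD,YB}. Our last result justifies this procedure to all orders. Let $Z^\omega$ be the partition function on $\R^3$ obtained by adding the one-body potential $\omega^2|x|^2/4$ to \eqref{form} before taking the closure.

\begin{theorem}\label{thm:trap}
For $z\in\DD$ and $\omega>0$, $Z^\omega(z)$ is finite and non-zero, and
\begin{equation}\label{lda}
\lim_{\omega\to0}\,(\beta\omega)^3\ln Z^\omega(z)=\sum_{N+M\ge1}\frac{b_{N,M}}{(N+M)^{3/2}}\,z_1^Nz_2^M
\end{equation}
locally uniformly in $\DD$.
\end{theorem}

For example, at $\alpha=0$ the interaction lowers the $s$-wave levels of the relative two-body motion from $\omega(2j+\frac32)$ to $\omega(2j+\frac12)$, $j\ge0$, and leaves the other levels unchanged \cite{Busch}. The coefficient of $z_1z_2$ on the left side of \eqref{lda} is therefore $\frac12$, which gives the Beth--Uhlenbeck value $b_{1,1}=\sqrt2$. In contrast to the model of \cite{MS}, the interaction thus survives the thermodynamic limit.

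The constant $c_0$ produced by our proof is far too small for a comparison with experiments. For $\alpha>0$ the factor $e^{-\beta\kappa^2}$ in \eqref{radius} is natural, since it is the fugacity at which a dilute gas of bound pairs is expected to condense. The power of $1+\beta\kappa^2$ comes from our entropy bound and is probably unnecessary.

\section{Outline of the proof}\label{sec:outline}

In Section~\ref{sec:energy} we show that $\E$ is local and that it controls a small power of the momenta. This yields a bound on the $n$-particle partition function which exceeds that of an ideal classical gas only by a factor exponential in $n$.

In Section~\ref{sec:boxes} we divide space into boxes of thermal size. If Dirichlet walls are placed on all their faces, the Gibbs operator factorizes. The true Gibbs operator is a sum, over sets $X$ of faces, of alternating sums that measure the joint effect of removing the walls in $X$.

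The main step, in Section~\ref{sec:walls}, is to show that such an alternating sum is exponentially small in $|X|$, up to a factor exponential in $n$. A wave in $\R^{3n}$ travels a distance at most $t$ in time $t$, so the $n$ particles together travel at most $\sqrt n\,t$. They can thus reach only $O(n+\sqrt n\,t)$ walls, and if $|X|$ is larger than this, the alternating sum of wave propagators vanishes. This gives a bound in operator norm, which the entropy bound converts into a bound in trace norm.

All factors exponential in $n$ are absorbed by a small fugacity. A standard theorem on polymer models then gives Theorems~\ref{thm:main} and~\ref{thm:corr} in Section~\ref{sec:conv}, and Theorem~\ref{thm:trap} in Section~\ref{sec:trap}.

By rescaling lengths we may assume that $\beta=1$, and we do so from now on. We set $\mu=1+\kappa^2$. The letter $c$ denotes universal constants, whose values may change from line to line. A subset of $\R^{3n}$, or a function on it, is called \emph{symmetric} if it is invariant under permutations of particles of the same species.

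\section{Energy and entropy bounds}\label{sec:energy}

\subsection{The form near a collision plane}

For the moment we allow functions \eqref{core} without any antisymmetry. Suppose that the supports of $\phi=g_{ij}v$ and $\psi=g_{ij}u$ meet no plane other than $\pi_{ij}$, so that $u$ and $v$ are smooth. Off the plane we have $\Delta g_{ij}=2\alpha^2g_{ij}$, and hence
\[
-\Delta\psi=-g_{ij}^{-1}\,\nabla\cdot(g_{ij}^2\nabla u)-2\alpha^2\psi .
\]
We use $r=x_i-y_j$, $(x_i+y_j)/2$ and the remaining positions as coordinates, and integrate by parts over $|r|>\ve$. The boundary term is a bounded multiple of the integral of $\bar v\,\hat r\cdot\nabla_ru$, taken at $r=\ve\hat r$, over the unit vectors $\hat r$ and the other coordinates. It is $O(\ve)$, because $\hat r$ has mean zero. Thus
\begin{equation}\label{local}
\E(\phi,\psi)=\int g_{ij}^2\left(\nabla\bar v\cdot\nabla u-2\alpha^2\,\bar vu\right)\dd\vec x .
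\end{equation}
The supports in \eqref{core} are compact and avoid $\Sigma$, so a fine partition of unity reduces the general case to this one. It follows that the limit \eqref{form} exists and is a Hermitian form, which vanishes on pairs of functions with disjoint supports. The IMS formula for \eqref{local}, in its polarized version, also carries over. It gives
\begin{equation}\label{ims}
\E(\chi\psi)=\re\E(\chi^2\psi,\psi)+\big\||\nabla\chi|\psi\big\|^2
\end{equation}
for smooth real $\chi$.

Let $\CC_0(\Omega)$ consist of those $\psi\in\CC(\Omega)$ for which each $\psi/g_{ij}$ is independent of $r=x_i-y_j$ in a neighborhood of $\pi_{ij}$. For such $\psi$, the function $-\Delta\psi$, computed off the planes, is square integrable. We denote it by $H\psi$. On $\CC_0(\Omega)$, therefore, $\E$ is the form of a densely defined symmetric operator.

Given $\psi\in\CC(\Omega)$, replace $u=\psi/g_{ij}$ near each plane by $u+\vartheta(r/\delta)(u|_{r=0}-u)$, where $\vartheta\in C_c^\infty(\R^3)$ is radial and equal to $1$ near the origin. For small $\delta$ this defines $\psi^\delta\in\CC_0(\Omega)$. The change in $u$ is bounded in $C^1$ and supported where $|r|\le c\delta$. Since $g^2$ is locally integrable, \eqref{local} shows that
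\begin{equation}\label{dense}
\|\psi-\psi^\delta\|\to0,\qquad\E(\psi-\psi^\delta)\to0,\qquad\E(\psi^\delta)\to\E(\psi)\qquad\text{as }\delta\to0.
\end{equation}

\subsection{A lower bound on $\E$}

Stability of the model is known \cite{NM}, and we claim no novelty for it. We need a version that retains part of the kinetic energy, and give a complete proof. For a function $h(p)$ of the momentum, $\dG_\sigma(h)$ denotes its sum over the particles of species $\sigma$. We write $\dG=\dG_1+\dG_2$ and $H_0=\dG(p^2)$.

\begin{lemma}\label{lem:energy}
Let $\theta:\R^3\to(0,\infty)$ be continuous, with $p^2-\theta(p)$ bounded from below. Assume that $p^{-2}-\theta(p)^{-1}$ is integrable and that
\begin{equation}\label{cond}
\int_{\R^3}\left(\frac1{p^2}-\frac1{\theta(p)}\right)\dd p\ge2\pi^2\alpha .
\end{equation}
Then $\E(\psi)\ge\langle\psi,\dG(p^2-\theta)\psi\rangle$ for all $N$, $M$ and $\psi\in\CC(\R^3)$.
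\end{lemma}

\begin{proof}
The case $NM=0$ is trivial, so let $N,M\ge1$. For smooth $\phi$, let $A\phi=\sqrt{NM}\,\phi|_{\pi_{11}}$, regarded as a function of $x=x_1=y_1$ and the other $n-2$ positions. We first show that, for $\phi\in\HH_{N,M}(\R^3)\cap H^1$ and $\ve>0$,
\begin{equation}\label{pair}
\|Ae^{-\ve H_0}\phi\|^2\le I_\ve\,\langle\phi,\dG(\theta)\phi\rangle,\qquad
I_\ve=\int\frac{e^{-4\ve p^2}}{2\theta(p)}\,\frac{\dd p}{(2\pi)^3}.
\end{equation}
For real $h\in L^2(\R^3)$, let $a_{\sigma,x}[h]$ annihilate a particle of species $\sigma$ in the state with momentum-space wave function $(2\pi)^{-3/2}h(p)e^{-ip\cdot x}$. The anticommutation relations and Plancherel's theorem give
\begin{equation}\label{car}
\|a_{\sigma,x}[h]\|^2\le\int h^2\,\frac{\dd p}{(2\pi)^3},\qquad
\int\|a_{\sigma,x}[h]\phi\|^2\,\dd x=\langle\phi,\dG_\sigma(h^2)\phi\rangle .
\end{equation}
Put $v(p)=e^{2\ve p^2}\theta(p)$ and $h_t(p)=e^{-\ve p^2-tv(p)}$. Up to a sign and a contraction acting on the other $n-2$ particles, $(Ae^{-\ve H_0}\phi)(x)$ equals
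\[
a_{2,x}[h_0]\,a_{1,x}[h_0]\phi=\int_0^\infty\Big(a_{2,x}[h_t]\,a_{1,x}[vh_t]+a_{2,x}[vh_t]\,a_{1,x}[h_t]\Big)\phi\,\dd t .
\]
We have $\int_0^\infty h_t^2\,\dd t=e^{-4\ve p^2}/(2\theta)$ and $\int_0^\infty v^2h_t^2\,\dd t=\theta/2$. By \eqref{car} and the Cauchy--Schwarz inequality in $t$, the first term has $L^2$ norm at most $I_\ve^{1/2}\langle\phi,\dG_1(\theta/2)\phi\rangle^{1/2}$. After anticommuting the two factors, the second term obeys the same bound with $\dG_2$. Adding the two gives \eqref{pair}.

By \eqref{dense} and Fatou's lemma, it suffices to prove the lemma for $\psi\in\CC_0(\R^3)$. In a tube around $\pi_{11}$ we then have $\psi=g(r)\eta$, where $\eta$ is a smooth, compactly supported function of the other coordinates. Let $\xi=8\pi\sqrt{NM}\,\eta$. Write $H_0=-2\Delta_r+H_0'$, with $H_0'$ acting on the other coordinates. Since $-2\Delta g=8\pi\delta-2\alpha^2g$ on $\R^3$, and all planes contribute equally by antisymmetry,
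\begin{equation}\label{green}
\langle H_0\phi,\psi\rangle=\langle\phi,H\psi\rangle+\langle A\phi,\xi\rangle
\end{equation}
for smooth $\phi\in\HH_{N,M}(\R^3)$.

Set $\psi_\ve=e^{-\ve H_0}\psi$. In computing $\psi_{2\ve}$ on $\pi_{11}$ we may replace $\psi$ by $g(r)\eta$, with an error that is exponentially small in $1/\ve$, uniformly on the support of $\xi$. Moreover,
\[
(e^{4\ve\Delta}g)(0)=(4\pi\ve)^{-1/2}-\alpha+O(\sqrt\ve),\qquad e^{-2\ve H_0'}\eta=\eta+O(\ve).
\]
Hence, as $\ve\to0$,
\begin{equation}\label{charge}
\langle A\psi_{2\ve},\xi\rangle=\gamma_\ve\|\xi\|^2+o(1),\qquad
\gamma_\ve=\frac{(4\pi\ve)^{-1/2}-\alpha}{8\pi}=\int\frac{e^{-4\ve p^2}}{2p^2}\,\frac{\dd p}{(2\pi)^3}-\frac\alpha{8\pi}.
\end{equation}
We use this first in \eqref{green} with $\phi=\psi_{2\ve}$, and then together with \eqref{pair} for $\phi=\psi_\ve$. This gives
\begin{align*}
\langle\psi_\ve,H_0\psi_\ve\rangle&=\E(\psi)+\gamma_\ve\|\xi\|^2+o(1),\\
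2\gamma_\ve\|\xi\|^2&\le I_\ve\|\xi\|^2+\langle\psi_\ve,\dG(\theta)\psi_\ve\rangle+o(1).
\end{align*}
Consequently,
\[
\E(\psi)\ge\langle\psi_\ve,\dG(p^2-\theta)\psi_\ve\rangle+(\gamma_\ve-I_\ve)\|\xi\|^2+o(1).
\]
By \eqref{cond}, $\gamma_\ve-I_\ve$ has a non-negative limit. Fatou's lemma completes the proof.
\end{proof}

For $\theta=p^2+m^2$ with $m>0$, the integral in \eqref{cond} equals $2\pi^2m$. Letting $m\downarrow\kappa$, we obtain
\begin{equation}\label{stab}
\E(\psi)\ge-\kappa^2n\,\|\psi\|^2 .
\end{equation}
Next take $\theta=p^2+\mu-q(p)$, where $q(p)=c_1(p^2/\mu)^{1/4}$ and $0<c_1\le\frac12$. Then $q\le(p^2+\mu)/2$, and so
\[
0\le\int\left(\frac1\theta-\frac1{p^2+\mu}\right)\dd p\le\int\frac{2q(p)}{(p^2+\mu)^2}\,\dd p=\frac{c\,c_1}{\sqrt\mu}.
\]
Since $\sqrt\mu-\kappa\ge1/(2\sqrt\mu)$, condition \eqref{cond} holds for a small universal $c_1$. With this choice,
\begin{equation}\label{coerc}
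\E(\psi)+\kappa^2n\|\psi\|^2\ge\langle\psi,\dG(q)\psi\rangle-n\|\psi\|^2 .
\end{equation}

\subsection{Counting states}

With Theorem~\ref{thm:trap} in mind, we include from now on a continuous external potential $U\ge0$. None of our bounds will depend on it. The form
\[
\K(\phi,\psi)=\E(\phi,\psi)+\langle\phi,(\dG(U)+\kappa^2n)\psi\rangle
\]
is non-negative by \eqref{stab}. It is closable on $\CC_0(\Omega)$, being the form of a symmetric operator, and hence on $\CC(\Omega)$ by \eqref{dense}. Let $K_\Omega\ge0$ be the operator associated with the closure. For $U=0$ it equals $H_\Omega+\kappa^2n$. The closed forms for different $\Omega$ are all restrictions of the one for $\R^3$, and we denote them by $\K$ as well.

Let $\chi$ be smooth, real and symmetric, with $\chi$ and $\nabla\chi$ bounded. Then multiplication by $\chi$ is continuous in the form norm. Indeed, we may assume $|\chi|\le\frac12$, add the identities \eqref{ims} for $\chi$ and $(1-\chi^2)^{1/2}$, and use $\K\ge0$. In particular, \eqref{ims} holds for $\K$ on the whole form domain of $K_\Omega$.

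\begin{proposition}\label{prop:entropy}
For every bounded open $\Omega$,
\begin{equation}\label{entropy}
\tr_{\HH_{N,M}(\Omega)}e^{-K_\Omega/2}\le\frac{(c\,\mu^{3/2}|\Omega|)^n}{N!\,M!}.
\end{equation}
\end{proposition}

\begin{proof}
The trace is the supremum of $\sum_ke^{-\K(\psi_k)/2}$ over finite orthonormal families in $\CC(\Omega)$. By \eqref{coerc} and Jensen's inequality, such a sum is at most
\[
e^{n/2}\sum_k\langle\psi_k,e^{-\dG(q)/2}\psi_k\rangle\le e^{n/2}\,\frac{\big(\tr 1_\Omega\,e^{-q/2}\,1_\Omega\big)^n}{N!\,M!}.
\]
The one-body trace equals $(2\pi)^{-3}|\Omega|\int e^{-q(p)/2}\dd p=c\,\mu^{3/2}|\Omega|$.
\end{proof}

\section{Decoupling into small boxes}\label{sec:boxes}

For bounded open $\Omega$, we define the trace class operator
\[
R_\Omega=\bigoplus_{N,M}z_1^Nz_2^M\,e^{\kappa^2n}\,e^{-K_\Omega}
\]
on the Fock space over $L^2(\Omega)\otimes\mathbb{C}^2$. Its trace is the partition function.

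\begin{lemma}\label{lem:factor}
If $\Omega$ is the disjoint union of bounded open sets $\Omega_1$ and $\Omega_2$, then $R_\Omega=R_{\Omega_1}\otimes R_{\Omega_2}$ under the usual factorization of Fock space.
\end{lemma}

\begin{proof}
The potential is bounded and additive, so we may take $U=0$. By locality, $\E$ is diagonal with respect to the numbers $N_k,M_k$ of particles in $\Omega_k$. We fix these numbers and put $n_k=N_k+M_k$. Restriction to $\Omega_1^{n_1}\times\Omega_2^{n_2}$, followed by multiplication by a constant, identifies the corresponding sector with $\HH_{N_1,M_1}(\Omega_1)\otimes\HH_{N_2,M_2}(\Omega_2)$. We have to show that $H_\Omega$ becomes $\tilde H=H_{\Omega_1}\otimes1+1\otimes H_{\Omega_2}$.

Let $J_k$ and $\Sigma_k$ be the product in \eqref{core} and the set $\Sigma$ for the particles of group $k$. Let $\mathcal D$ consist of the functions $J_1J_2f$ in the sector, with $f$ smooth and compactly supported in $(\Omega_1^{n_1}\setminus\Sigma_1)\times(\Omega_2^{n_2}\setminus\Sigma_2)$. This space contains the algebraic tensor product of $\CC(\Omega_1)$ and $\CC(\Omega_2)$, which is a form core for $\tilde H$. Any such $f$ is a $C^1$ limit of finite sums of products, with supports in a fixed compact subset and with the same antisymmetry. By \eqref{local}, $\mathcal D$ therefore lies in the form domain of $\tilde H$. On $\mathcal D$, the form of $\tilde H$ is obtained by applying $\E$ to one group of variables, integrating over the other, and adding the two results.

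Particles from different groups cannot collide. Hence the part of $\CC(\Omega)$ in our sector consists of those elements of $\mathcal D$ that vanish near simultaneous collisions in both groups. On these functions the two forms agree, again by \eqref{local}. It remains to see that they are dense in $\mathcal D$.

Let $r$ and $r'$ be the relative coordinates of an interacting pair in the first and in the second group, and let $\varrho=(|r|^2+|r'|^2)^{1/2}$. For each choice of the two pairs we multiply by a smooth function of $\varrho$ with values in $[0,1]$, which vanishes for $\varrho\le\delta^2$, equals $1$ for $\varrho\ge\delta$, and has derivative at most $c/(\varrho|\ln\delta|)$. Near $\varrho=0$, the radial part of the measure $g(r)^2g(r')^2\dd r\,\dd r'$ is comparable to the two-dimensional measure $\dd|r|\,\dd|r'|$. The error in the squared form norm is thus $O(1/|\ln\delta|)$, and it vanishes as $\delta\to0$.
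\end{proof}

For $x\in\Z^3$, let $Q_x$ be the closed unit cube centered at $x$. A \emph{link} $\ell$ is a pair of nearest neighbors in $\Z^3$, and $F_\ell$ is the closed face shared by their cubes. For finite $W\subset\Z^3$, let $E(W)$ be the set of links contained in $W$.

Fix a bounded open set $\Lambda$. For $Y\subset E(W)$ we define
\begin{equation}
\Omega(W,Y)=\Big(\Lambda\cap\bigcup_{x\in W}Q_x\Big)\setminus\bigcup_{\ell\notin Y}F_\ell ,
\end{equation}
where the last union is over all links of $\Z^3$ that are not in $Y$. Thus there is a wall on every face except those in $Y$. Up to a null set, $\Omega(W,Y)$ is independent of $Y$, and so is the Hilbert space. Also $|\Omega(W,Y)|\le|W|$.

The cubes containing a given point are connected to each other through faces containing that point. This has three consequences:
\begin{itemize}
\item The set $\Omega(W,Y)$ is open.
\item If $W$ is partitioned into sets $W_j$ such that each link of $Y$ lies in one of them, then $\Omega(W,Y)$ is the disjoint union of the sets $\Omega(W_j,Y\cap E(W_j))$.
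\item With $V=\{x:Q_x\cap\Lambda\ne\emptyset\}$, we have $\Omega(V,E(V))=\Lambda$.
\end{itemize}

For $X\subset E(W)$, let
\begin{equation}\label{defD}
D(W,X)=\sum_{Y\subset X}(-1)^{|X\setminus Y|}R_{\Omega(W,Y)}.
\end{equation}
Inclusion--exclusion gives
\begin{equation}\label{incl}
R_\Lambda=\sum_{X\subset E(V)}D(V,X).
\end{equation}
If each link of $X$ lies in one block of a partition $\{W_j\}$ of $V$, then Lemma~\ref{lem:factor} implies
\begin{equation}\label{Dfactor}
D(V,X)=\bigotimes_jD(W_j,X\cap E(W_j)).
\end{equation}

\section{A bound on the effect of the walls}\label{sec:walls}

\subsection{Finite speed of propagation}

Fix $N$ and $M$ with $n\ge1$, and let $C_\Omega(t)=\cos(t\sqrt{K_\Omega})$. For $G\subset\R^{3n}$, let $G_d$ be the set of points at Euclidean distance less than $d$ from $G$. The use of the wave equation to estimate heat kernels goes back to \cite{CGT}. The proof of part (a) below follows the ideas of \cite{CT,Sik}.

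\begin{lemma}\label{lem:speed}
Let $\Omega,\Omega'\subset\R^3$ be bounded and open, and let $G,G'\subset\R^{3n}$ be symmetric Borel sets.
\begin{itemize}
\item[(a)] If $|t|<\dist(G,G')$, then $1_{G'}C_\Omega(t)1_G=0$.
\item[(b)] If $\Omega$ and $\Omega'$ differ by a null set and $\Omega^n\cap G_d=(\Omega')^n\cap G_d$, then $C_\Omega(t)1_G=C_{\Omega'}(t)1_G$ for $|t|<d$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $0<d<\dist(G,G')$. By mollifying a truncated distance function we find a smooth, bounded, symmetric $w$ with $|\nabla w|\le1$, $w=0$ on $G$ and $w=d$ on $G'$. For $s\ge1$, let $\chi=e^{(s-1)w}$ and $u=(K_\Omega+s^2)^{-1}1_G\psi$. By \eqref{ims} and $\K\ge0$,
\[
\|\chi u\|\,\|\psi\|\ge\re\langle\chi^2u,(K_\Omega+s^2)u\rangle\ge\big(s^2-(s-1)^2\big)\|\chi u\|^2\ge s\|\chi u\|^2 .
\]
Hence $s\|1_{G'}u\|\le e^{-(s-1)d}\|\psi\|$. For any $\phi$, the bounded continuous function $h(t)=\langle\phi,1_{G'}C_\Omega(t)1_G\psi\rangle$ therefore satisfies
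\[
\int_0^\infty e^{-st}h(t)\,\dd t=s\,\langle\phi,1_{G'}u\rangle=O(e^{-sd})\qquad\text{as }s\to+\infty .
\]
It follows that $\int_0^de^{s(d-t)}h(t)\,\dd t$, which is an entire function of $s$ of exponential type, is bounded on the real and imaginary axes. By the Phragm\'en--Lindel\"of theorem it is bounded in each quadrant, and hence constant. It tends to zero as $s\to-\infty$, so it vanishes identically. Thus $h=0$ on $[0,d]$. Since $h$ is even, this proves (a).

(b) Fix $0<t_0<d$ and let $\delta=(d-t_0)/5$. By density it suffices to compare the two operators, for $|t|\le t_0$, on smooth $\psi$ with compact support in $G_\delta\cap\Omega^n$ away from the planes. Such a $\psi$ is in the domain of $K_\Omega$. Hence $u(t)=C_\Omega(t)\psi$ is twice continuously differentiable in $L^2$ and solves $u''=-K_\Omega u$. By (a), $u$ and $u''$ vanish outside $G_{t_0+2\delta}$.

Choose smooth symmetric cutoffs $\chi_1,\chi_2$, bounded with bounded gradients and supported in $G_d$, such that $\chi_1=1$ on $G_{t_0+2\delta}$ and $\chi_2=1$ near the support of $\chi_1$. Both map $\CC(\Omega)$ into $\CC(\Omega')$ and conversely. If $u_k\in\CC(\Omega)$ converges to $u(t)$ in the form norm, then so does $\chi_1u_k$. This shows that $u(t)$ lies in the form domain of $K_{\Omega'}$. It also shows that $\K((1-\chi_2)v,u(t))=0$ for $v\in\CC(\Omega')$. Therefore
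\[
\K(v,u)=\K(\chi_2v,u)=-\langle\chi_2v,u''\rangle=-\langle v,u''\rangle .
\]
So $u(t)$ is in the domain of $K_{\Omega'}$ and $u''=-K_{\Omega'}u$. By the spectral theorem, the only solution with $u(0)=\psi$ and $u'(0)=0$ is $C_{\Omega'}(t)\psi$.
\end{proof}

\subsection{Cancellation in the alternating sum}

We now fix $W$ and $X\subset E(W)$, and abbreviate $K_Y=K_{\Omega(W,Y)}$ and $C_Y=C_{\Omega(W,Y)}$. A direct use of Lemma~\ref{lem:speed}(b) would only show that walls far from all initial positions do not matter. This is not enough, since there are about $n|t|^3$ walls within reach. We shall instead follow individual paths, using Chebyshev polynomials as in Carne's work on Markov chains \cite{Carne}.

\begin{lemma}\label{lem:cancel}
There is a universal constant $c_2$ such that
\begin{equation}\label{cancel}
\sum_{Y\subset X}(-1)^{|X\setminus Y|}C_Y(t)=0\qquad\text{whenever}\quad|X|>c_2\big(n+\sqrt n\,|t|\big).
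\end{equation}
\end{lemma}

\begin{proof}
Let $m=\lfloor|t|\rfloor+1$ and $T_Y=C_Y(t/m)$, so that $|t|/m<1$. Then $C_Y(t)$ is the Chebyshev polynomial of degree $m$ evaluated at $T_Y$. It is thus enough to prove that the alternating sum of $T_Y^j$ vanishes for each $0\le j\le m$.

The configuration space is bounded. We can therefore partition it into finitely many symmetric Borel sets $G^\nu$, such that each $G^\nu$ lies within distance $1$ of the orbit $\mathcal O^\nu$ of a single point under the permutations. Inserting this partition, we write $T_Y^j$ as a finite sum of terms
\begin{equation}\label{path}
1_{G^{\nu_j}}\,T_Y\,1_{G^{\nu_{j-1}}}\cdots T_Y\,1_{G^{\nu_0}} .
\end{equation}
We claim that the alternating sum of \eqref{path} vanishes for each fixed sequence $\nu_0,\dots,\nu_j$.

If two consecutive sets are more than a distance $1$ apart, then \eqref{path} is zero for all $Y$, by Lemma~\ref{lem:speed}(a). Otherwise consecutive orbits are at most a distance $3$ apart. Permutations are isometries, so we can successively choose $\vec x^{\,i}\in\mathcal O^{\nu_i}$ with $|\vec x^{\,i+1}-\vec x^{\,i}|\le3$. Joining the successive positions of each particle gives $n$ polygonal curves in $\R^3$. By the Cauchy--Schwarz inequality their total length is at most $3\sqrt n\,m$, so they are covered by at most $n+3\sqrt n\,m$ unit balls. The number of faces within distance $2$ of the curves is therefore at most
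\[
c\,(n+3\sqrt n\,m)\le c_2\big(n+\sqrt n\,|t|\big).
\]

By assumption there is then a link $\ell\in X$ whose face is farther than $2$ from all the curves. In a configuration within distance $1$ of $G^{\nu_i}$, every particle is within distance $2$ of a particle of $\vec x^{\,i}$, and hence does not lie on $F_\ell$. Adding $\ell$ to $Y$, or removing it, changes $\Omega(W,Y)$ only on $F_\ell$. By Lemma~\ref{lem:speed}(b), this operation leaves each $T_Y1_{G^{\nu_i}}$ unchanged, and hence also \eqref{path}. It reverses the sign $(-1)^{|X\setminus Y|}$, so the terms cancel in pairs.
\end{proof}

Note that the number of terms \eqref{path} is irrelevant, since the expansion is used only to prove an identity.

\subsection{A bound on the trace norm}

\begin{proposition}\label{prop:walls}
For every $s>0$ there is a constant $c_s$, depending only on $s$, such that on each space $\HH_{N,M}$
\begin{equation}\label{walls}
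\Big\|\sum_{Y\subset X}(-1)^{|X\setminus Y|}e^{-K_Y}\Big\|_1\le e^{-s|X|}\,\frac{(c_s\,\mu^{3/2}|W|)^n}{N!\,M!}.
\end{equation}
\end{proposition}

\begin{proof}
Let $k=|X|$ and denote the operator on the left by $S$. For $k=0$ the claim follows from Proposition~\ref{prop:entropy}, and for $k\ge1$, $n=0$ we have $S=0$. So let $k,n\ge1$. By the spectral theorem,
\[
e^{-K_Y}=\frac1{\sqrt{4\pi}}\int_\R e^{-t^2/4}\,C_Y(t)\,\dd t .
\]
The sum in \eqref{cancel} always has norm at most $2^k$. By Lemma~\ref{lem:cancel}, its norm is therefore at most
\[
2^k\exp\!\Big(2s'\big[c_2(n+\sqrt n\,|t|)-k\big]\Big)
\]
for all $t$ and all $s'>0$. Since $(4\pi)^{-1/2}\int e^{-t^2/4+b|t|}\dd t\le2e^{b^2}$, we obtain
\begin{equation}\label{opnorm}
\|S\|\le2^{k+1}e^{-2s'k}\exp\!\big((2s'c_2+4s'^2c_2^2)\,n\big).
\end{equation}
The functional $\tr|\cdot|^{1/2}$ is subadditive on compact operators \cite{McC}. Proposition~\ref{prop:entropy} thus gives
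\begin{equation}\label{half}
\tr|S|^{1/2}\le\sum_{Y\subset X}\tr e^{-K_Y/2}\le2^k\,\frac{(c\,\mu^{3/2}|W|)^n}{N!\,M!}.
\end{equation}
We insert \eqref{opnorm} and \eqref{half} into $\|S\|_1\le\|S\|^{1/2}\tr|S|^{1/2}$. As $2^{(3k+1)/2}\le4^k$, the choice $s'=s+\ln4$ yields \eqref{walls}.
\end{proof}

\section{Convergence of the expansion}\label{sec:conv}

We apply Proposition~\ref{prop:walls} with $s=32$, and choose $c_0=\min\{1,1/(8c_{32})\}$ in \eqref{radius}. Multiplying \eqref{walls} by $|z_1|^N|z_2|^Me^{\kappa^2n}$ and summing over $N$ and $M$, we find
\begin{equation}\label{Dbound}
\|D(W,X)\|_1\le e^{-32|X|+|W|/4}\qquad\text{for }z\in\DD .
\end{equation}
For the partition function $Z_x=\tr D(\{x\},\emptyset)$ of a single box, the same sum without the vacuum term gives $|Z_x-1|\le e^{1/4}-1<\frac12$.

\subsection{The polymer representation}

In order to treat both theorems at once, we insert two observables. Let $S_1,S_2\subset V$ be non-empty sets that are connected in $\Z^3$, and let $O_i\in\mathfrak A(\Lambda\cap\bigcup_{x\in S_i}Q_x)$ with $\|O_i\|\le1$. For complex $\tau_i$ with $|\tau_i|\le e^{-32|S_i|}$, consider
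\begin{equation}\label{Ztau}
Z(\tau)=\tr\big[(1+\tau_1O_1)(1+\tau_2O_2)R_\Lambda\big]=\sum_{I\subset\{1,2\}}\ \sum_{X\subset E(V)}\tr\big[O_I\,D(V,X)\big].
\end{equation}
Here $O_I$ is the ordered product of the $\tau_iO_i$ with $i\in I$, and we used \eqref{incl}.

A pair $(X,I)$ determines a partition of $V$, namely the finest one in which each link of $X$ and each $S_i$ with $i\in I$ lies in a single block. By \eqref{Dfactor}, the trace in \eqref{Ztau} is a product over these blocks. No fermionic signs arise: each factor in \eqref{Dfactor} conserves the particle number, so only the even part of the observable in each block contributes. A block consisting of a single site, with no link and no observable, contributes $Z_x$. Collecting the other blocks, we obtain
\begin{equation}\label{polymer}
Z(\tau)=\Big(\prod_{x\in V}Z_x\Big)\,\Xi,\qquad\Xi=\sum_{\{W_1,\dots,W_k\}}\ \prod_{j=1}^k\zeta(W_j).
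\end{equation}
The sum is over all families, possibly empty, of pairwise disjoint non-empty connected subsets of $V$. The activities are
\begin{equation}
\zeta(W)=\Big(\prod_{x\in W}Z_x^{-1}\Big)\sum_{(X,I)}\tr\big[O_I\,D(W,X)\big],
\end{equation}
where the sum runs over those $(X,I)\ne(\emptyset,\emptyset)$ whose links and sets $S_i$ lie in $W$ and join it into one block.

There are at most $4\cdot8^{|W|}$ such pairs. In each of them every site of $W$ belongs to a link or to one of the $S_i$, so $|W|\le2|X|+\sum_{i\in I}|S_i|$. With \eqref{Dbound} and $|Z_x|\ge\frac12$, this gives
\begin{equation}\label{zeta}
|\zeta(W)|\le2^{|W|}\cdot4\cdot8^{|W|}\,e^{-16|W|+|W|/4}\le e^{-11|W|}.
\end{equation}
A connected set of $k$ sites containing $x$ is the range of a walk of fewer than $2k$ steps starting at $x$, obtained by going around a spanning tree. There are thus at most $36^k\le e^{4k}$ such sets, and
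\begin{equation}\label{KPcond}
\sum_{W\ni x}|\zeta(W)|\,e^{6|W|}\le\sum_{k\ge1}e^{-k}<1\qquad\text{for all }x .
\end{equation}

We use the theorem of Koteck\'y and Preiss \cite{KP} in the following form. It is obtained by choosing their functions $a$ and $d$ as $|W|$ and $5|W|$, and grouping clusters according to their union.

\begin{proposition}[\cite{KP}]\label{prop:KP}
Suppose that $\sum_{W\ni x}|\zeta(W)|e^{6|W|}<1$ for all $x$. Then
\begin{equation}\label{KP}
\Xi=\exp\Big(\sum_{W\subset V}\varphi(W)\Big),\qquad\sum_{W\ni x}|\varphi(W)|\,e^{5|W|}\le1\quad\text{for all }x,
\end{equation}
where the sums are over connected sets. Each $\varphi(W)$ is an analytic function of the activities $\zeta(W')$ with $W'\subset W$. This function does not depend on $V$, is covariant under lattice translations, and vanishes when these activities vanish.
\end{proposition}

\subsection{The pressure}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
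Take $U=0$ and $\tau=0$. By \eqref{polymer} and \eqref{KP}, $Z_\Lambda$ has no zeros in $\DD$, and
\begin{equation}\label{px}
\ln Z_\Lambda=\sum_{x\in V}p_x,\qquad p_x=\ln Z_x+\sum_{W\ni x}\frac{\varphi(W)}{|W|}.
\end{equation}
Each $p_x$ is analytic in $\DD$, vanishes at $z=0$, and satisfies $|p_x|\le2$.

If all cubes of $W$ are contained in $\Lambda$, then $\varphi(W)$ has a value that is independent of $\Lambda$ and invariant under lattice translations. The same holds for $Z_x$. Let $p$ be the expression $p_0$ formed with these bulk values, the sum now running over all finite connected $W\subset\Z^3$ containing $0$. By \eqref{KP} it converges uniformly in $\DD$, and $|p|\le2$.

For $\Lambda=\Lambda_L$, the terms in $p_x$ agree with their bulk values unless $|W|\ge\dist(x,\partial\Lambda_L)$. Hence $|p_x-p|\le c\,e^{-\dist(x,\partial\Lambda_L)}$. Since $|V|=L^3+O(L^2)$, summing over $x$ gives
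\[
|\ln Z_{\Lambda_L}-L^3p|\le cL^2\qquad\text{for }L\ge1 .
\]
This is \eqref{limit}, with $P=(4\pi)^{3/2}p$. The bound on $b_{N,M}$ is Cauchy's estimate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:virial}]
The map $\Phi(z)=(z_1\partial_1P,z_2\partial_2P)$ satisfies $\Phi(0)=0$ and $\Phi'(0)=1$. On $\frac12\DD$, Cauchy's estimates give
\[
\|\Phi'(z)-1\|\le c\,|z|/z_*^2,\qquad|\partial_\sigma P(z)-1|\le c\,|z|/z_*^2 .
\]
Both quantities are at most $\frac12$ on a ball whose radius is a small universal multiple of $z_*^2$. By the contraction principle, $\Phi$ has an analytic inverse on a polydisc of radius $c_0'z_*^2$, with values in that ball. The coefficients of $P$ are real, so this inverse maps real points to real points. Since $\partial_\sigma P\ge\frac12$ there, $z_\sigma$ has the sign of $\rho_\sigma$.
\end{proof}

\subsection{Decay of correlations}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
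Take $U=0$ and $\Lambda=\Lambda_L$, with $L$ so large that $\Lambda$ contains the open balls $B_i$. Let $S_i=\{x:Q_x\cap B_i\ne\emptyset\}$. These sets are connected, and $|S_i|\le c(1+R)^3$. We may assume $\|O_i\|=1$.

The quantity $\varphi(W)$ depends on $\tau_i$ only if $W\supset S_i$. Differentiating $\ln Z(\tau)$ at $\tau=0$ therefore gives
\begin{align*}
\langle O_1\rangle_L&=\sum_{W\supset S_1}\partial_{\tau_1}\varphi(W)\big|_{\tau=0},\\
\langle O_1O_2\rangle_L-\langle O_1\rangle_L\langle O_2\rangle_L&=\sum_{W\supset S_1\cup S_2}\partial_{\tau_1}\partial_{\tau_2}\varphi(W)\big|_{\tau=0}.
\end{align*}
By \eqref{KP} and Cauchy's formula on the circles $|\tau_i|=e^{-32|S_i|}$, the terms with $|W|\ge k$ contribute at most $e^{32(|S_1|+|S_2|)-5k}$ to either sum. Each single term is independent of $L$ for large $L$, so the limits exist. Finally, a connected set containing both $S_1$ and $S_2$ has at least $\dist(B_1,B_2)-2$ sites. This proves \eqref{decay}, since $\lambda>1$ in our units.
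\end{proof}

\section{The trapped gas}\label{sec:trap}

It remains to prove Theorem~\ref{thm:trap}. The bounds of Section~\ref{sec:conv} hold for every continuous $U\ge0$. For $\tau=0$ the activities of single sites vanish, and we redefine $\varphi(\{x\})=\ln Z_x$. Displaying the dependence on $\Lambda$, $U$ and $z$, we then have
\begin{equation}\label{trap1}
\ln\tr R_\Lambda=\sum_{W\subset V}\varphi_\Lambda^U(W;z),\qquad|\varphi_\Lambda^U(W;z)|\le e^{5-5|W|}\qquad\text{for }z\in\DD .
\end{equation}
We omit the index $\Lambda$ for the bulk values.

Let $U_W$ be the minimum of $U$ on the cubes of $W$. A constant potential amounts to a change of fugacity, so
\begin{equation}\label{shift}
\varphi_\Lambda^U(W;z)=\varphi_\Lambda^{(U-U_W)_+}\big(W;e^{-U_W}z\big).
\end{equation}
These functions vanish at $z=0$. The Schwarz lemma thus improves \eqref{trap1} to
\begin{equation}\label{trap2}
|\varphi_\Lambda^U(W;z)|\le e^{5-5|W|}\,e^{-U_W}.
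\end{equation}
Now let $U=\omega^2|x|^2/4$. For connected $W\ni0$ we have $U_{W+x}\ge\omega^2(|x|-|W|)_+^2/4$, and hence
\begin{equation}\label{trap3}
\sum_{x\in\Z^3}e^{-U_{W+x}}\le c\,\big(\omega^{-3}+|W|^3\big).
\end{equation}
Recall that there are at most $e^{4k}$ such sets $W$ with $k$ sites. By \eqref{trap2} and \eqref{trap3}, we can therefore take $\Lambda=\Lambda_L$ in \eqref{trap1} and let $L\to\infty$ by dominated convergence.

The space $\CC(\R^3)$ is the increasing union of the spaces $\CC(\Lambda_L)$. By the min-max principle, the trace in each sector increases to the corresponding trace on $\R^3$. For positive fugacities in $\DD$, monotone convergence shows that $\tr R_{\Lambda_L}\to Z^\omega(z)$, and the limit is finite by the previous paragraph. Dominated convergence extends this to all $z\in\DD$. Hence $Z^\omega$ has no zeros in $\DD$, and
\begin{equation}\label{trap4}
\omega^3\ln Z^\omega(z)=\sum_{W\ni0}\frac1{|W|}\ \omega^3\sum_{x\in\Z^3}\varphi^U(W+x;z).
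\end{equation}

Fix $W$, and let $\omega\to0$ with $\omega x\to y$. The oscillation $\delta$ of $U$ on the cubes of $W+x$ then tends to zero. The potential $U-U_{W+x}$ changes each $n$-particle trace on these cubes by a factor between $e^{-n\delta}$ and $1$. By Proposition~\ref{prop:entropy} the activities converge, and \eqref{shift} gives
\[
\varphi^U(W+x;z)\to\varphi^0\big(W;e^{-|y|^2/4}z\big).
\]
The bounds \eqref{trap2} and \eqref{trap3} allow us to pass to the limit in both sums in \eqref{trap4}. With the function $p=(4\pi)^{-3/2}P$ from the proof of Theorem~\ref{thm:main}, we obtain
\[
\lim_{\omega\to0}\omega^3\ln Z^\omega(z)=\int_{\R^3}p\big(e^{-|y|^2/4}z\big)\,\dd y=\sum_{N+M\ge1}\frac{b_{N,M}}{(N+M)^{3/2}}\,z_1^Nz_2^M .
\]
For $\omega\le1$ the functions \eqref{trap4} are uniformly bounded on $\DD$, so the convergence is locally uniform. Theorem~\ref{thm:trap} is proved. \qed

\end{document}
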